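# A semiorthogonal decomposition for the moduli space of rank three bundles on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the moduli space of stable rank three bundles with fixed determinant of degree prime to $3$, on any curve of genus $g\ge2$. We construct in $D^b(M)$ all the indecomposable blocks predicted by the Gómez–Lee conjecture, with the predicted multiplicities, and prove that they are semiorthogonal. Their complement has zero Hochschild homology and zero rational Grothendieck group.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge 2$, and put $\gamma=g-1$. Write $J$ for its Jacobian and $C_m$ for its $m$-th symmetric power, which is empty if $m<0$. Let $M_C(r,\Lambda)$ be the moduli space of stable bundles of rank $r$ and determinant $\Lambda$, where $d=\deg\Lambda$ is prime to $r$. We write $D(X)$ for the bounded derived category of coherent sheaves.

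The basic problem is to decompose $D(M_C(r,\Lambda))$ into indecomposable pieces. The following is known.

* Narasimhan [Na] and Fonarev–Kuznetsov [FK] embedded $D(C)$ for $r=2$. For any $r$, with $d=1$ and large $g$, Belmans–Mukhopadhyay [BM] found two copies of $D(C)$ and two exceptional objects. They left open the systematic description for $r\geq3$. Lee–Moon [LM] embedded $D(C_m)$ for $r>2m$.
* For $r=2$, Tevelev–Torres [TT] and Xu–Yau [XY] constructed all the expected blocks. Tevelev [Tev] later proved that their complement is zero.
* For $r=3$, Gómez–Lee [GL] computed the motive (see also [FHP]). They conjectured a decomposition with two copies of $D(C_{m_1}\times C_{m_2})$ for each ordered pair with $m_1+m_2<2\gamma$, and one copy for each ordered pair with $m_1+m_2=2\gamma$.
* The strongest result for $r\ge3$ is Xu's partial decomposition [Xu]. For $r=3$ it contains one copy of $D(C_{m_1}\times C_{m_2})$ if $2m_1+m_2\le3\gamma$ and $m_1+2m_2\le 3\gamma$, and a second copy if both inequalities are strict. Its complement has nonzero Hochschild homology in every genus.

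From now on $M=M_C(3,\Lambda)$.

**Theorem 1.** *For every curve $C$ of genus $g\geq2$ and every $\Lambda$ with $3\nmid d$, the category $D(M)$ has a semiorthogonal decomposition whose components are:*

1. *one copy of $D(C_{\gamma-|n_1|}\times C_{\gamma-|n_2|})$ for each pair of integers $-\gamma\le n_1,n_2\le\gamma$;*
2. *$2N^2$ copies of $D(J\times C_{\gamma-N})$ for each $1\le N\le\gamma$;*
3. *a category $\mathcal P$ with $HH_*(\mathcal P)=0$ and $K_0(\mathcal P)\otimes\mathbb Q=0$.*

The blocks in (1) and (2) have no nontrivial semiorthogonal decompositions, by Lin's criterion [Li]. They are exactly the blocks obtained from the Gómez–Lee list by applying Toda's decomposition of $D(C_m)$ for $m\ge g$. As $g\to\infty$, Xu's collection supplies three quarters of the blocks in (1) and one quarter of those in (2).

Theorem 1 is thus the rank three counterpart of [TT, XY]. It falls short of the literal Gómez–Lee conjecture in two respects. I do not prove that $\mathcal P=0$. For $g\ge3$, I also do not prove that the blocks can be regrouped into the larger, decomposable components of that conjecture.

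**Method.** As in [XY, LM, Xu], we compare $M$ with the stack of all bundles. As in [Xu], the kernels come from global Weyl modules. Outside Xu's range these kernels violate the weight bounds needed for the comparison. Three new steps overcome this.

* We restrict the functors to certain admissible subcategories of $D(C_{m_1}\times C_{m_2})$. On these, the offending weights vanish after pushforward (Lemma 7).
* We prove a vanishing theorem beyond the weight bounds, by using rank two vanishing on the unstable strata (Proposition 4).
* We move the Jacobian blocks to the next power of the determinant line bundle (Lemma 8).

## 2. Cohomology on the stack

### 2.1 Notation

Let $\mathfrak B$ be the stack of rank three bundles $E$ with an isomorphism $\det E\cong\Lambda$, and let $\mathfrak M$ be its stable locus. We also write $E$ for the universal bundle, and $R\Gamma(S,-)$ for pushforward from $S\times\mathfrak B$ to $\mathfrak B$. Put
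$$L=\det R\Gamma(C,E)^{-1}.$$
For any line bundle $A$ on $C$, both $R\Gamma(C,E\otimes A)$ and $R\Gamma(C,E^\vee\otimes A)$ have determinant $L^{-1}$. The phrase "by symmetry" refers to $E\mapsto E^\vee$. This preserves $L$ and replaces $d$ by $-d$.

The map $\mathfrak M\to M$ is a $\mu_3$-gerbe, and $D(M)$ is the summand of $\operatorname{Perf}(\mathfrak M)$ on which $\mu_3$ acts trivially. The group $\mu_3$ acts on $E$ with character $1$ and on $L$ with character $-d$. The canonical bundle of $M$ pulls back to $L^{-6}$. So Serre duality reads
$$R\Gamma(\mathfrak M,L^{-j}\otimes V)^*\cong R\Gamma(\mathfrak M,L^{j-6}\otimes V^\vee)[8\gamma].\tag{1}$$

A perfect complex has *degree $\le m$ in $E$* if it lies in the thick subcategory generated by the objects
$$R\Gamma(C^i,F\otimes E^{\boxtimes i}),\qquad i\le m,\quad F\in D(C^i).$$
Degree in $E^\vee$ is defined in the same way. Degree bounds add under tensor products, and dualizing exchanges the two kinds of degree. Since $E^\vee\cong\wedge^2E\otimes\Lambda^{-1}$, a factor $E^\vee$ counts as degree two in $E$, and conversely. We use the same terminology in rank two.

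### 2.2 Unstable strata

Fix an unstable Harder–Narasimhan type. Let $\mathfrak Z$ be the stack of graded bundles $\bigoplus E_i$ of this type, with the $E_i$ semistable of decreasing slopes. Put
$$\mathcal N=\bigoplus_{i<i'}H^1(C,E_i^\vee\otimes E_{i'}),\qquad \mathcal N'=\bigoplus_{i<i'}R\Gamma(C,E_i^\vee\otimes E_{i'}\otimes\omega_C).$$

We use the following standard result ([TW, §1]; see also [HL]). The local cohomology of a perfect complex $V$ along the stratum has a filtration whose graded pieces, up to shift, are the summands of
$$R\Gamma\big(\mathfrak Z,\ V\otimes\det\mathcal N\otimes\operatorname{Sym}^s(\mathcal N\oplus\mathcal N')\big),\qquad s\ge0.\tag{2}$$
Only the part invariant under the central torus of $\mathfrak Z$ contributes, so only finitely many $s$ occur. The codimensions of the strata tend to infinity, so each cohomology group on $\mathfrak B$ involves only finitely many strata.

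For $\nu\in-d/3+\mathbb Z$, let $\mathfrak S_\nu$ be the stack of split bundles $E=A\oplus Q$, with $A$ a line bundle of degree $d/3+\nu$. Note that $\nu$ is never an integer. Let $\mathbb G_m$ act on $A$ by $t^2$ and on $Q$ by $t^{-1}$. The *weights* of a complex on $\mathfrak S_\nu$ are the weights on its derived fibres, divided by $3$. Thus $A$, $Q$ and $L$ have weights $2/3$, $-1/3$ and $-\nu$.

**Lemma 2.** *Consider an unstable stratum whose first or last graded piece is a line bundle of degree $d/3+\nu$. Suppose that all weights $w$ of $V$ on $\mathfrak S_\nu$ satisfy*
$$\operatorname{sgn}(\nu)\,w<2\gamma+(3-j)|\nu|.\tag{3}$$
*Then $L^{-j}\otimes V$ has no local cohomology along this stratum. If (3) holds for all $\nu$, then*
$$R\Gamma(\mathfrak B,L^{-j}\otimes V)=R\Gamma(\mathfrak M,L^{-j}\otimes V).$$

*Proof.* We have $\nu>0$ for a first piece and $\nu<0$ for a last piece. Multiply all weights by $\operatorname{sgn}\nu$. By Riemann–Roch, $\det\mathcal N$ then has weight $-2\gamma-3|\nu|$. The weights of $\mathcal N\oplus\mathcal N'$ are at most $0$, and $L^{-j}$ has weight $j|\nu|$. So all weights in (2), applied to $L^{-j}\otimes V$, are negative.

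In rank three, every unstable type begins or ends with a line bundle. This gives the last assertion. ∎

### 2.3 Borel–Weil–Bott

Let $G=SL_3$. The next lemma is part of Teleman's theory [Tel]; see [Xu, §3] for arbitrary determinant. We include a proof by Demazure's method.

**Lemma 3.**

(a) *In rank two or three, with any fixed determinant, $R\Gamma(\mathfrak B,L^{-j}\otimes V)=0$ whenever $j>0$ and $V$ has finite degree.*

(b) *Fix finitely many points $x$, with formal coordinates and formal trivializations of $\Lambda$. Let $U$ be a finite-dimensional rational representation of $\prod_xG[[t]]$, and let $U_E$ be the associated bundle on $\mathfrak B$. Then pullback gives an isomorphism*
$$H^*\Big(\prod_xG[[t]],U\Big)\cong H^*(\mathfrak B,U_E).$$

*Proof.* (a) Let $r$ be the rank. A full flag in $E_x$ is the same as a chain of bundles $\cdots\subset E_i\subset E_{i+1}\subset\cdots$ with $E_0=E$ and $E_{i+r}=E_i(x)$. Forgetting one residue class of indices gives $r$ structures of $\mathbb P^1$-bundle on the stack of flagged bundles.

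The line bundle $L_i=\det R\Gamma(C,E_i)^{-1}$ has degree $1$ on fibres of the $i$-th kind and degree $0$ on the others. The $i$-th relative canonical bundle is $\omega_i=L_{i-1}L_i^{-2}L_{i+1}$. Its *total degree*, the sum of its $r$ fibre degrees, is zero.

Let $W$ be a vector bundle that descends along all $r$ fibrations. Let $\mathcal L$ be a line bundle of degree $e<0$ on fibres of the $i$-th kind. If $e=-1$, then $\mathcal L\otimes W$ has no cohomology. Otherwise
$$H^n(\mathcal L\otimes W)\cong H^{n-1}(\mathcal L\otimes\omega_i^{e+1}\otimes W).\tag{4}$$
By induction on $n$, these groups vanish for every $\mathcal L$ of negative total degree.

Apply this with $\mathcal L=L^{-j}$ and $W=F\otimes E^{\boxtimes m}$, where $F$ is a vector bundle, over any open subset of $(C\setminus x)^m$. Finitely many such sets cover $C^m$, so the Čech complex gives (a).

(b) By dévissage we may take $U$ irreducible. By the Borel–Weil theorem, it then suffices to compare the cohomology of a character of a product of Iwahori groups with that of the associated line bundle on the flagged stack.

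The $\mathbb P^1$-bundles above are pulled back from the maps $BI\to BP$, where $I$ is the Iwahori group and $P$ is a minimal parahoric containing it. So the reductions (4) hold compatibly on both sides. A character has total degree zero at each point. Hence a nontrivial character has some negative fibre degree, and induction on $n$ reduces us to the trivial character.

In that case $H^*(G[[t]],\mathbb C)=\mathbb C$, by the case $\lambda=\mu=0$ of (W3) below. Also $H^*(\mathfrak B,\mathcal O)=H^*(M,\mathcal O)=\mathbb C$, by Lemma 2 and because $M$ is Fano. ∎

### 2.4 Vanishing beyond the weight bound

**Proposition 4.** *Suppose that $V$ has degree $<6\gamma$ in $E$, or degree $<6\gamma$ in $E^\vee$. Then $R\Gamma(\mathfrak M,L^{-j}\otimes V)=0$ for $j=2,3,4$.*

*Proof.* We first prove a rank two statement. Let $\mathfrak M_2$ be the stack of semistable rank two bundles with any fixed determinant. Then
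$$R\Gamma(\mathfrak M_2,L^{-i}\otimes V')=0\quad\text{if } i\in\{1,2\}\text{ and }V'\text{ has degree}<2\gamma.\tag{5}$$
Indeed, consider a stratum with graded bundle $B\oplus B'$, where $\delta=\deg B-\deg B'>0$. Give $B$ and $B'$ the weights $1$ and $-1$. Every weight in (2) is less than $2\gamma+i\delta-2(\gamma+\delta)\le0$. So there is no local cohomology, and (5) follows from Lemma 3(a).

Now return to rank three. By (1) and symmetry, we may assume that $j\in\{2,3\}$ and $V=R\Gamma(C^m,F\otimes E^{\boxtimes m})$ with $m<6\gamma$. By Lemma 3(a), it suffices to show that all local cohomology vanishes.

All weights of $V$ are at least $-m/3>-2\gamma$. So Lemma 2 handles every stratum whose last piece is a line bundle.

The remaining strata have graded bundle $A\oplus Q$, with $\nu>0$ and $Q$ semistable of rank two. There $V$ is a direct sum of terms with $a$ factors $A$ and $b$ factors $Q$, where $a+b=m$. Such a term contributes to (2) only if its total weight is zero, that is, only if
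$$s=\frac{2a-b}{3}-2\gamma-(3-j)\nu.$$
Both $\mathcal N$ and $\mathcal N'$ have degree one in $Q$. Hence the product of this term with $\operatorname{Sym}^s(\mathcal N\oplus\mathcal N')$ has degree in $Q$ at most
$$b+s\le \tfrac23m-2\gamma<2\gamma.$$

Map $\mathfrak Z$ to the Picard stack by $A\oplus Q\mapsto A$. Each fibre is a stack $\mathfrak M_2$. On it, both $L$ and $\det\mathcal N=\det H^1(C,A^{-1}\otimes Q)$ restrict to the rank two bundle $L$. Thus (5), with $i=j-1$, gives vanishing on every fibre. By base change, (2) vanishes. ∎

## 3. The kernels

Identify $\lambda=(m_1,m_2)\in\mathbb N^2$ with the dominant weight $m_1\omega_1+m_2\omega_2$ of $G$. Write $\le$ for the dominance order, and put $C_\lambda=C_{m_1}\times C_{m_2}$.

### 3.1 Weyl modules

Let $\mathbb W_\lambda$ be the global Weyl module of $\mathfrak{sl}_3[t]$. Let $R_\lambda$ be the coordinate ring of $\operatorname{Sym}^{m_1}\mathbb A^1\times\operatorname{Sym}^{m_2}\mathbb A^1$. We use three known results.

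**(W1)** The weights of $\mathbb W_\lambda$ are $\le\lambda$. Its endomorphism ring and its $\lambda$-weight space are both $R_\lambda$, and it is free of finite rank over $R_\lambda$. Its fibre at the origin is the local Weyl module $W_\lambda$. See [CI, §2].

**(W2)** Consider the reduced arc scheme of the quadric $\sum x_iy_i=0$ in $\mathbb C^3\oplus(\mathbb C^3)^*$. The part of its coordinate ring of bidegree $\lambda$ is the graded dual of $\mathbb W_\lambda$. See [FM].

**(W3)** Let $\mu^*=-w_0\mu$. In graded integrable modules, summing over grading shifts, $\operatorname{Ext}^i(\mathbb W_\lambda,(W_{\mu^*})^*)$ equals $\mathbb C$ if $i=0$ and $\lambda=\mu$, and is zero otherwise. See [CI, Kh, FKM].

Induction on highest weights in (W3) shows that $R\operatorname{Hom}(\mathbb W_\lambda,W_\mu)$ is zero unless $\lambda\le\mu$, and equals $\mathbb C$ for $\lambda=\mu$. Now resolve $W_\lambda$ by the Koszul complex over $R_\lambda$. This gives
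$$R\operatorname{Hom}(W_\lambda,W_\mu)=0\ \text{ unless }\lambda\le\mu,\qquad R\operatorname{Hom}_{R_\lambda}(\mathbb C,\mathbb C)\xrightarrow{\ \sim\ }R\operatorname{Hom}(W_\lambda,W_\lambda).\tag{6}$$
The second map is induced by $\mathbb W_\lambda\otimes_{R_\lambda}-$. These are also the Ext groups over $G[[t]]$, since both are computed by continuous Lie algebra cohomology relative to $\mathfrak{sl}_3$.

### 3.2 An explicit resolution

For a bundle $B$ on $C$, let $B^{(m)}$ be the invariant pushforward of $B^{\boxtimes m}$ to $C_m$. Then
$$R\Gamma(C_m,B^{(m)})=\operatorname{Sym}^mR\Gamma(C,B).$$
Let $\varepsilon_m$ be the line bundle on $C_m$ formed by the alternating functions on $C^m$.

Consider $E^{\boxtimes m_1}\boxtimes(E^\vee)^{\boxtimes m_2}$ on $C^{m_1}\times C^{m_2}\times\mathfrak B$. A *matching* is a set of disjoint pairs, each consisting of a factor $E$ and a factor $E^\vee$. To a matching, attach the product of the unmatched factors, restricted to the locus where matched points coincide.

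The contractions $E\otimes E^\vee\to\mathcal O$, with Koszul signs, make these sheaves into a complex graded by the size of the matching. Push it forward to $C_\lambda\times\mathfrak B$ and take $S_{m_1}\times S_{m_2}$-invariants. We obtain a complex $\mathcal K^\bullet_\lambda$ with terms
$$\mathcal K_\lambda^i=\sigma_{i*}\big(E^{(m_1-i)}\boxtimes\varepsilon_i\boxtimes(E^\vee)^{(m_2-i)}\big),\qquad \sigma_i(D_1,D,D_2)=(D_1+D,\,D_2+D).\tag{7}$$

**Lemma 5.** *The complex $\mathcal K_\lambda^\bullet$ is a right resolution of a vector bundle $\mathcal W_\lambda$. The completion of $\mathcal W_\lambda$ at a point $\sum_x\lambda_x\,x\in C_\lambda$ is associated to the completion of $\bigotimes_x\mathbb W_{\lambda_x}$.*

*Proof.* After completing and trivializing $E$ on formal discs, the complex is a tensor product over the points $x$. So it suffices to treat $C=\mathbb A^1$ with $E$ trivial. In that case, the graded dual of $\bigoplus_\lambda\mathcal K_\lambda^\bullet$ is the Koszul complex of the quadrics
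$$f_n=\sum_{i=1}^3\sum_{a+b=n}x_{i,a}y_{i,b},\qquad n\ge0.$$
These quadrics define the arc scheme in (W2).

Assign weights to the variables as follows:

* $x_{1,a}$ and $y_{1,a}$ have weight $a^2$;
* $x_{2,a}$ has weight $(a+\frac12)^2$, and $y_{2,a}$ has weight $(a-\frac12)^2$;
* $x_{3,a}$ and $y_{3,a}$ have weight $a^2+1$.

The unique lowest term of $f_{2s}$ is $x_{1,s}y_{1,s}$, and that of $f_{2s+1}$ is $x_{2,s}y_{2,s+1}$. These monomials are squarefree and pairwise coprime. Hence the $f_n$ form a regular sequence and generate a radical ideal. Now apply (W2) and (W1). ∎

Define
$$\Phi_\lambda:D(C_\lambda)\to\operatorname{Perf}(\mathfrak B),\qquad \Phi_\lambda(F)=R\Gamma(C_\lambda,F\otimes\mathcal W_\lambda).$$
The next statement is the rank three case of the orthogonality on the stack found in [Xu].

**Proposition 6.** *The functor $\Phi_\lambda$ is fully faithful. Moreover, $R\operatorname{Hom}_{\mathfrak B}(\Phi_\lambda F,\Phi_\mu F')=0$ unless $\lambda\le\mu$.*

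*Proof.* These Hom complexes are computed from the pushforward of $\mathcal W_\lambda^\vee\otimes\mathcal W_\mu$ to $C_\lambda\times C_\mu$. This pushforward has coherent cohomology sheaves, by §2.2 and the properness of the good moduli spaces of $\mathfrak M$ and of the stacks $\mathfrak Z$. By Nakayama's lemma, both assertions can therefore be checked on skyscraper sheaves.

Take skyscrapers at $\sum\lambda_xx$ and $\sum\mu_xx$. By Lemmas 3(b) and 5, the Hom complex between their images is
$$\bigotimes_xR\operatorname{Hom}_{G[[t]]}(W_{\lambda_x},W_{\mu_x}).$$
By (6), this vanishes unless $\lambda_x\le\mu_x$ for all $x$. In particular it vanishes unless $\lambda\le\mu$.

If $\lambda=\mu$, these inequalities force the two points to coincide. In that case the second part of (6) says that $\Phi_\lambda$ induces an isomorphism on Ext groups. ∎

## 4. The blocks

### 4.1 Subcategories of a symmetric power

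Let $m=\gamma+n$ with $n\ge1$, and let $u:C_m\to\operatorname{Pic}^mC\cong J$ be the Abel–Jacobi map. For $a\in d/3+\mathbb Z$, choose a line bundle $A$ with $\deg A+d/3=a$. Thus $a$ is the slope of $E\otimes A$. Put
$$\mathcal J_a=u^*D(J)\otimes A^{(m)}.$$
This subcategory depends only on $a$.

Toda's theorem [To], in the form given by the projectivization formula [JL, BK], says that $\mathcal J_a\simeq D(J)$ and that for every $a$,
$$D(C_{\gamma+n})=\langle D(C_{\gamma-n}),\mathcal J_a,\mathcal J_{a+1},\dots,\mathcal J_{a+n-1}\rangle.\tag{8}$$
As $A$ varies in its degree, the bundles $A^{(m)}$ form a spanning class of $\mathcal J_a$. Indeed, they correspond to $\operatorname{Pic}^0(J)$, which spans $D(J)$ by Mukai's equivalence.

For $\lambda=(m_1,m_2)$, put
$$n_i=m_i-\gamma,\qquad p=\frac{2n_1+n_2}3,\qquad q=\frac{n_1+2n_2}3.$$
Then $n_1=2p-q$ and $n_2=2q-p$. By (7),
$$\Phi_\lambda(F)\text{ has degree}\le3(\gamma+q)\text{ in }E\text{ and degree}\le3(\gamma+p)\text{ in }E^\vee.\tag{9}$$

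We define two admissible subcategories $\mathcal D_\lambda^+$ and $\mathcal D_\lambda^-$ of $D(C_\lambda)$.

* If $p,q<0$, put $\mathcal D_\lambda^\pm=D(C_\lambda)$.
* If $p,q>0$, put $\mathcal D_\lambda^\pm=0$.
* If $p\ge0\ge q$, then $n_1\ge0\ge n_2$. Put $\mathcal D^\pm_\lambda=\mathcal S^\pm\boxtimes D(C_{m_2})$, where
$$\mathcal S^+=\langle\mathcal J_a:|a|<p\rangle^\perp,\qquad \mathcal S^-=\langle\mathcal J_a:q-p<a<-p\rangle.$$
* If $q\ge0\ge p$, use the symmetric definition, exchanging the two factors and replacing $d$ by $-d$.

The last two definitions agree when $p=q=0$.

In the third case, apply (8) to the $n_1$ indices in $[q-p,p)$. This gives
$$\mathcal S^+=\langle D(C_{\gamma-n_1}),\ \mathcal J_a:q-p\le a\le-p\rangle.\tag{10}$$
Applying (8) instead to the indices in $(q-p,p]$ gives
$$\mathcal S^-\subset\langle\mathcal J_a:|a|\le p\rangle^\perp.\tag{11}$$

### 4.2 Levels and types

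We use six *levels*. The levels $k=-1,0,1$ have sign $+$, and the levels $k=2,3,4$ have sign $-$. An *object of level $k$* is a complex
$$X=\Phi_\lambda(F),\qquad 0\ne F\in\mathcal D_\lambda^{\pm},\qquad m_1-m_2\equiv kd\pmod 3,$$
where the sign is that of the level.

The congruence says that $L^k\otimes X$ descends to $M$. Each $\lambda$ satisfies it for exactly one level of each sign. Also, $p$ and $q$ are integers if $3\mid k$, and neither is an integer otherwise.

We say that $X$ has *type I* if $p\ge0\ge q$, and *type II* if $q\ge0\ge p$. If $p,q<0$, then $X$ has both types.

**Lemma 7.** *Let $X$ have level $k$ and type I, and let $w$ be a weight of $X$ on $\mathfrak S_\nu$.*

(a) *$X$ has degree $\le3\gamma$ in $E$, and $w\ge-\gamma$. Both inequalities are strict unless $k=0$.*

(b) *$w\le\gamma+|\nu|$. This inequality is strict unless $k=\pm1$.*

*For type II, the same statements hold with $E^\vee$ and $-w$ in place of $E$ and $w$.*

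*Proof.* Type II follows from type I by symmetry.

(a) Use (9) and $q\le0$. If $q=0$, then $3\mid k$ and $\mathcal S^-=0$, so $k=0$.

(b) If $p<0$, then (9) gives $w<\gamma$. So assume $p\ge0\ge q$. Weight bounds are preserved by cones and direct summands. We may therefore take $F=F_1\boxtimes F_2$ with $F_1\in\mathcal S^\pm$, and treat each term of (7) separately.

Fix a point $E=A\oplus Q$ of $\mathfrak S_\nu$. The bundle $E^{(m_1-i)}$ is the direct sum over $l$ of the pushforwards of $A^{(m_1-i-l)}\boxtimes Q^{(l)}$. Put $s=i+l$. The corresponding summand $T_{i,l}$ of $R\Gamma(C_\lambda,F\otimes\mathcal K^i_\lambda)$ has weights at most
$$\tfrac23(m_1-s)-\tfrac13l+\tfrac13(m_2-i)=\gamma+p-s.\tag{12}$$

The complex $T_{i,l}$ is the cohomology of an object on $C_{m_1-s}\times(C_l\times C_i\times C_{m_2-i})$. Push this object forward along the first factor. Each derived fibre of the result is a sum of shifts of
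$$R\Gamma\big(C_{m_1},\ F_1\otimes A^{(m_1)}\otimes\mathcal O_{D+C_{m_1-s}}\big)\tag{13}$$
for some effective divisor $D$ of degree $s$.

Iterate the exact sequence
$$0\to\mathcal O(-x)^{(m)}\to\mathcal O_{C_m}\to\mathcal O_{x+C_{m-1}}\to0.$$
It shows that $\mathcal O_{D+C_{m_1-s}}$ lies in the triangulated category generated by the bundles $\mathcal O(-D')^{(m_1)}$ with $0\le D'\le D$. So (13) is built from the complexes
$$R\operatorname{Hom}\big(A^{-1}(D')^{(m_1)},F_1\big).$$
The first argument lies in $\mathcal J_a$ with $a=-\nu+\deg D'$, so $|a|\le|\nu|+s$.

For sign $+$, it follows that $T_{i,l}=0$ whenever $|\nu|+s<p$. By (12), the surviving weights are at most $\gamma+|\nu|$.

For sign $-$, (11) gives $T_{i,l}=0$ whenever $|\nu|+s\le p$. So the inequality is strict.

Finally, at level $0$ the group $\mu_3$ acts trivially on $X$, so $w$ is an integer. Since $\nu$ is not an integer, the inequality is again strict. ∎

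**Lemma 8.** *Suppose that $p\ge0\ge q$. Let $F=A^{(m_1)}\boxtimes F_2$, where $a=\deg A+d/3$ satisfies $q-p<a<-p$. Then on $\mathfrak M$, the object $L^{-1}\otimes\Phi_\lambda(F)$ is an iterated extension of restrictions of complexes of degree $<3\gamma$ in $E^\vee$.*

*Proof.* The $i$-th term of (7) contributes
$$\operatorname{Sym}^{m_1-i}R\Gamma(C,E\otimes A)\otimes V_i,$$
where $V_i$ has degree $\le m_2-i$ in $E^\vee$.

On $\mathfrak M$, the bundle $E\otimes A$ is stable of slope $a<0$. Hence $R\Gamma(C,E\otimes A)=H[-1]$ for a vector bundle $H$ of rank $h=3(\gamma-a)$ and determinant $L$. Therefore
$$\operatorname{Sym}^{l}(H[-1])=\wedge^lH[-l]\cong L\otimes\wedge^{h-l}H^\vee[-l].$$
By Serre duality on $C$, the bundle $H^\vee=R\Gamma(C,E^\vee\otimes A^{-1}\otimes\omega_C)$ has degree one in $E^\vee$. Taking $l=m_1-i$, the total degree in $E^\vee$ is at most
$$h-m_1+m_2=3\gamma-3(a+p-q)<3\gamma.\qquad∎$$

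## 5. Semiorthogonality

**Proposition 9.** *Let $X$ and $Y$ be objects of levels $k$ and $k'$.*

(a) *If $k=k'$, then $R\operatorname{Hom}_{\mathfrak B}(X,Y)=R\operatorname{Hom}_{\mathfrak M}(X,Y)$.*

(b) *If $k-k'\equiv j\pmod 6$ with $1\le j\le5$, then $R\Gamma(\mathfrak M,L^{-j}\otimes X^\vee\otimes Y)=0$.*

*Proof.* Put $V=X^\vee\otimes Y$. By Lemma 7, the weights of $X$ and $Y$ have absolute value at most $\gamma+|\nu|$. For an object whose level is not $\pm1$, this bound is strict. Thus the weights of $V$ satisfy
$$|w|\le2\gamma+2|\nu|.\tag{14}$$
Lemma 2 with $j=0$ proves (a).

For (b), Serre duality exchanges $(X,Y,j)$ with $(Y,X,6-j)$. So we may assume $j\le3$. There are four cases.

*Case 1: $j=1$.* At least one of the two levels is not $\pm1$, so (14) is strict. Apply Lemmas 2 and 3(a).

*Case 2: $j=2$ or $3$, and the types are opposite.* By symmetry, assume that $X$ has type II and $Y$ has type I. Then $X^\vee$ and $Y$ both have degree $\le3\gamma$ in $E$. The two levels are not both $0$, so one of these bounds is strict. Apply Proposition 4.

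In the remaining cases we may assume, by symmetry, that both objects have type I.

*Case 3: $j=2$, both of type I.* The weights of $X$ and $Y$ lie in $[-\gamma,\gamma+|\nu|]$. So the weights of $V$ satisfy $|w|\le2\gamma+|\nu|$. By Lemma 7, equality would force one level to be $0$ and the other to be $\pm1$. This is impossible because $k-k'$ is even. Apply Lemmas 2 and 3(a).

*Case 4: $j=3$, both of type I.* One of the two levels has sign $-$. By Serre duality we may assume it is the level of $X=\Phi_\lambda(F)$. If $p,q<0$, then $X$ also has type II, and Case 2 applies. Otherwise $F\in\mathcal S^-\boxtimes D(C_{m_2})$.

The functor $L^k\otimes\Phi_\lambda:D(C_\lambda)\to D(M)$ has a right adjoint. So it suffices to check the vanishing on a spanning class of each component $\mathcal J_a\boxtimes D(C_{m_2})$. We may thus take $F$ as in Lemma 8.

By Lemmas 7(a) and 8, the restriction of $L^{-3}\otimes V$ to $\mathfrak M$ is an iterated extension of objects $L^{-4}\otimes V'$, with $V'$ of degree $<6\gamma$ in $E$. These have no cohomology by Proposition 4. ∎

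Propositions 6 and 9 show that the functors
$$L^k\otimes\Phi_\lambda:\mathcal D^\pm_\lambda\longrightarrow D(M),\qquad -1\le k\le4,\quad m_1-m_2\equiv kd\pmod3,\tag{15}$$
are fully faithful. They also show that the images are semiorthogonal when ordered first by increasing $k$, and then by any total order on $\lambda$ refining dominance.

Only finitely many $\mathcal D_\lambda^\pm$ are nonzero. By (8) and (10), each of them decomposes into derived categories of smooth projective varieties. Hence the images are admissible. Let $\mathcal P$ be their common right orthogonal.

## 6. Counting the blocks

Decompose every $\mathcal D^\pm_\lambda$ using (8) and (10). At most one $n_i$ is positive, so only blocks of the two kinds in Theorem 1 occur.

### Blocks of the first kind

Let $|n_1|,|n_2|\le\gamma$. The block $D(C_{\gamma-|n_1|}\times C_{\gamma-|n_2|})$ occurs in $\mathcal D_\lambda^+$ exactly when $\min(p,q)\le0$. It occurs in $\mathcal D_\lambda^-$ exactly when $p,q<0$.

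The substitution $(n_1,n_2)\mapsto(-n_1,-n_2)$ maps the second set bijectively onto the complement of the first, and it does not change the block. This proves (1) of Theorem 1.

### Blocks of the second kind

Let $c(N)$ be the number of copies of $D(J\times C_{\gamma-N})$. They arise from $(n_1,n_2)=(n,-N)$ and $(-N,n)$, with $1\le n\le2N$.

If $n\le N/2$, each of these two weights contributes $n$ copies for each sign. This gives $4n$ copies in total.

If $n>N/2$, put $i=2N-n$. The indices $a$ for the two weights together run through $\frac13\mathbb Z\setminus\mathbb Z$. The substitution $a\mapsto3(a+N)$ maps $[q-p,-p]$ onto $[i,2i]$. So we must count the integers prime to $3$ in $[i,2i]$, and add the number of those in $(i,2i)$.

This total is $0,2,2$ for $i=0,1,2$, and it grows by $4$ when $i$ grows by $3$. So it equals $2\lfloor(2i+1)/3\rfloor$. Hence
$$c(N)=\sum_{1\le n\le N/2}4n+\sum_{0\le i<3N/2}2\left\lfloor\frac{2i+1}3\right\rfloor.$$
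This expression satisfies $c(0)=0$, $c(1)=2$ and
$$c(N+2)-c(N)=4\left(\left\lfloor \frac N2\right\rfloor+1\right)+4\left(\left\lceil\frac{3N}2\right\rceil+1\right)=8N+8.$$
Therefore $c(N)=2N^2$, which proves (2) of Theorem 1.

### The complement

Let $b(X)$ be the sum of the Betti numbers of a smooth projective variety $X$. It equals $\dim HH_*(X)$. Put $t_n=b(C_{\gamma-|n|})$. By (8),
$$b(C_{\gamma+n})=t_n+\max(n,0)\,b(J).$$

Twisting and dualizing identify $M$ with a moduli space for $d=1$. The motivic formula of [GL, Theorem 1.3] therefore gives
$$b(M)=2\sum_{n_1+n_2<0}b(C_{\gamma+n_1})\,b(C_{\gamma+n_2})+\sum_{n_1+n_2=0}b(C_{\gamma+n_1})\,b(C_{\gamma+n_2}).$$
Substitute the previous formula, and use $t_n=t_{-n}$ and $N+2\sum_{0<n<N}n=N^2$. We obtain
$$b(M)=\sum_{n_1,n_2}t_{n_1}t_{n_2}+\sum_{N=1}^{\gamma}2N^2\,b(J)\,t_N.$$
The right side is exactly the contribution of our blocks. Hochschild homology is additive in semiorthogonal decompositions [Ku], so $HH_*(\mathcal P)=0$.

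The projection onto $\mathcal P$ has a Fourier–Mukai kernel [Ku]. Its Mukai vector is an idempotent correspondence $e\in CH^*(M\times M)_{\mathbb Q}$. Since $HH_*(\mathcal P)=0$, this correspondence is homologically trivial.

By [FHP], the Chow motive of $M$ is a sum of Tate twists of motives of products of symmetric powers of $C$. So it is finite-dimensional in Kimura's sense. A numerically trivial endomorphism of a finite-dimensional object is nilpotent [AK, §9.1]. Applying this in the category of Chow motives modulo Tate twists gives $e=0$. Thus $K_0(\mathcal P)\otimes\mathbb Q=0$, and Theorem 1 is proved. ∎

**Example.** For $g=2$ and $d=1$, the nonzero categories in (15) are the derived categories of the following varieties.

| level | $-1$ | $0$ | $1$ | $2$ | $3$ | $4$ |
|---|---|---|---|---|---|---|
| varieties | $C,\ C_2$ | $\mathrm{pt},\ C\times C$ | $C,\ C_2$ | $C$ | $\mathrm{pt}$ | $C$ |

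This is exactly the Gómez–Lee list. It accounts for all of $b(M)=96$, whereas the collection of [Xu] accounts for $62$.

**Remark.** In every genus, each category in the Gómez–Lee list embeds individually in $D(M)$. Indeed, $m_1+m_2\le2\gamma$ means $p+q\le0$. By (9), the weights of $\Phi_\lambda(F)^\vee\otimes\Phi_\lambda(F')$ then have absolute value at most $2\gamma$. So Lemma 2 and Proposition 6 apply to all of $D(C_\lambda)$.

## References

[AK] Y. André, B. Kahn, *Nilpotence, radicaux et structures monoïdales*, Rend. Sem. Mat. Univ. Padova 108 (2002).

[BK] P. Belmans, A. Krug, *Derived categories of (nested) Hilbert schemes*, arXiv:1909.04321.

[BM] P. Belmans, S. Mukhopadhyay, *Admissible subcategories in derived categories of moduli of vector bundles on curves*, arXiv:1807.00216.

[CI] V. Chari, B. Ion, *BGG reciprocity for current algebras*, arXiv:1307.1440.

[FHP] L. Fu, V. Hoskins, S. Pepin Lehalleur, *Motives of moduli spaces of rank 3 vector bundles and Higgs bundles on a curve*, arXiv:2102.07546.

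[FK] A. Fonarev, A. Kuznetsov, *Derived categories of curves as components of Fano manifolds*, J. London Math. Soc. 97 (2018).

[FKM] E. Feigin, A. Khoroshkin, I. Makedonskyi, *Peter–Weyl, Howe and Schur–Weyl theorems for current groups*, arXiv:1906.03290.

[FM] E. Feigin, I. Makedonskyi, *Semi-infinite Plücker relations and Weyl modules*, arXiv:1709.05674.

[GL] T. Gómez, K.-S. Lee, *Motivic decompositions of moduli spaces of vector bundles on curves*, arXiv:2007.06067.

[HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).

[JL] Q. Jiang, N. C. Leung, *Derived category of projectivizations and flops*, arXiv:1811.12525.

[Kh] A. Khoroshkin, *Highest weight categories and Macdonald polynomials*, arXiv:1312.7053.

[Ku] A. Kuznetsov, *Hochschild homology and semiorthogonal decompositions*, arXiv:0904.4330.

[Li] X. Lin, *On nonexistence of semi-orthogonal decompositions in algebraic geometry*, arXiv:2107.09564.

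[LM] K.-S. Lee, H.-B. Moon, *Derived categories of symmetric products and moduli spaces of vector bundles on a curve*, arXiv:2309.15412.

[Na] M. S. Narasimhan, *Derived categories of moduli spaces of vector bundles on curves*, J. Geom. Phys. 122 (2017).

[Tel] C. Teleman, *Borel–Weil–Bott theory on the moduli stack of G-bundles over a curve*, Invent. Math. 134 (1998).

[Tev] J. Tevelev, *Braid and phantom*, arXiv:2304.01825.

[To] Y. Toda, *Semiorthogonal decompositions of stable pair moduli spaces via d-critical flips*, arXiv:1805.00183.

[TT] J. Tevelev, S. Torres, *The BGMN conjecture via stable pairs*, Duke Math. J. 173 (2024).

[TW] C. Teleman, C. Woodward, *The index formula for the moduli of G-bundles on a curve*, Ann. of Math. 170 (2009).

[Xu] K. Xu, *Moduli of bundles and semiorthogonal decomposition*, arXiv:2512.19948.

[XY] K. Xu, S.-T. Yau, *Semiorthogonal decomposition of $D^b(\mathrm{Bun}_2^L)$*, arXiv:2108.13353.
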